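\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}\newcommand{\fS}{\mathfrak S}
\newcommand{\Ainf}{A_{\mathrm{inf}}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\sm}{\mathrm{sm}}\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
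\newtheorem{rem}[subsection]{Remark}
\newtheorem{eg}[subsection]{Example}
\numberwithin{equation}{subsection}
\setlist[enumerate]{label={\upshape(\alph*)}}

\begin{document}

\title{A nonzero Chow motive with vanishing reductions\\ and vanishing $A_{\mathrm{inf}}$-cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the specialization of integral Chow motives is not conservative. For every $\eta>0$, there is a Chow motive over $\Q$ that stays nonzero over $\C$ and whose geometric reduction is zero at a set of primes of density greater than $1-\eta$. Its integral \'etale, de Rham, crystalline, and $\Ainf$-cohomologies vanish at every prime. The motive is an explicit summand of a power of the Fermat surface of a prime degree $p\ge 7$. To detect it, we prove that this surface has potentially good reduction at $p$ with torsion free de Rham cohomology but with torsion in its Hodge cohomology. A variant shows that specialization with $\F_p$-coefficients fails to be conservative in mixed characteristic $(0,q)$ for all primes $p\neq q$.
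\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{What integral $p$-adic cohomology sees}\label{questions}
Bhatt--Morrow--Scholze \cite{BMS18} in the case of good reduction, and \v{C}esnavi\v{c}ius--Koshikawa \cite{CK19} in the semistable case, attach to a proper, smooth $p$-adic variety a perfect complex $R\Gamma_{\Ainf}$ that specializes to its integral \'etale, de Rham, and crystalline cohomologies. One consequence is that the special fiber bounds the \'etale torsion of the generic fiber. Another is that, in the absence of de Rham torsion, the Galois representation determines the de Rham lattice \cite[7.9, 7.12, 8.7]{CK19}. For further inequalities between these torsions, see \cite{GL25} and \cite{AY25}.

One expects these theories to be realizations of a single object, the motive, so it is natural to ask whether the control that they provide extends to the motive itself.
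\begin{itemize}
\item Does an integral Chow motive over a number field vanish if its $\Ainf$-cohomology vanishes at every prime?
\item Does an integral Chow motive with good reduction vanish if its special fiber does?
\end{itemize}
With $\Q$-coefficients, positive answers are predicted by the conservativity conjecture (compare with \cite{Ayo07}), and they are known for motives that are built from curves \cite{Kim05}. We show that integrally both answers are negative, already for a summand of a power of a Fermat surface.

\begin{thm}\label{main}
Let $p\ge 7$ be a prime and let $X\subset\PP^3_\Q$ be the surface $x_0^p+x_1^p+x_2^p+x_3^p=0$. For an explicit $n$, the integral Chow motive of $X^n$ has a direct summand $M$ that is killed by a power of $p$ and has the following properties.
\begin{enumerate}
\item For every field $L$ of characteristic $0$, the motive $M_L$ is nonzero, even modulo $p$.
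\item For every prime $q\neq p$ that has even order in $\F_p^\times$, the reduction $M_{\overline\F_q}$ is the zero motive.
\item The singular cohomology of $M_\C$ with $\Z$-coefficients vanishes. So do the integral \'etale, de Rham, crystalline, and $\Ainf$-cohomologies of $M$ at every prime, including $p$ {\upshape(}see \S\ref{realizations}{\upshape)}.
\end{enumerate}
\end{thm}

The primes in (b) have density $1-2^{-v_2(p-1)}$, which is arbitrarily close to $1$ for suitable $p$. Every prime $q$ occurs in (b) for some $p$: it suffices to let $p$ be an odd prime divisor of $q^4+1$, since then $p\equiv1\bmod 8$.

\subsection{The failure of the Nakayama lemma}
By Theorem \ref{main}, the set of points of $\Spec\Z[\frac1p]$ at which a motive with good reduction vanishes geometrically need not be open, nor even constructible. In terms of cycles, for a smooth, projective scheme over $W(\overline\F_q)$, the kernel of specialization on correspondences may contain a nonzero idempotent. This happens even with finite coefficients prime to $q$, in contrast with the restriction theorems for relative $0$-cycles of \cite{SS10} and \cite{KEW16}. For this conclusion no relation between $p$ and $q$ is needed.

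\begin{thm}\label{pairs}
For any primes $p\ne q$, there are a smooth, projective surface $X$ over a number field, a place above $q$ at which $X$ has potentially good reduction {\upshape(}see \S\ref{setup}{\upshape)}, and a direct summand $M$ of the Chow motive with $\Z_{(p)}$-coefficients of a power of $X$ such that $M$ is nonzero modulo $p$ over every field extension, whereas the geometric special fiber of $M$ at that place is zero.
\end{thm}

\subsection{The method}
The ring $\Z_{(p)}[\fS_n]$ contains idempotents $e_m$ that test whether a vector space in characteristic $p$ has dimension at least $m$. They cut out summands $S_m(X)$ of the powers of $X$. In \S\ref{sec-smith} we show that $S_m(X)$ is nonzero if some good reduction of $X$ in characteristic $p$ has at least $m$ dimensions of even Hodge cohomology. We also show that, for suitable unirational surfaces in characteristic $q\neq p$, the motive $S_m$ vanishes as soon as $m$ exceeds the Euler characteristic $\chi$.

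Thus we need a surface with a unirational reduction in characteristic $q$ whose Hodge numbers jump in characteristic $p$. For Theorem \ref{main}~(c), its de Rham numbers must not jump. The Fermat surface of degree $p$ has all these properties. Its evident reduction at $p$ is a plane of multiplicity $p$, but in \S\ref{sec-fermat} we find a smooth model whose special fiber $Y$ satisfies
\begin{equation}\label{ann}
H^1_\dR(Y)=0\qquad\text{and}\qquad \dim H^0(Y,\Omega^1_Y)\ \ge\ \tbinom p3-(p^2-3p+3).
\end{equation}
The right side is positive for $p\ge7$, and $M$ is $S_{\chi+1}(X)$. In particular, $M$ comes from a variety that satisfies the torsion freeness assumption of \cite[8.7]{CK19}.

\subsection{Earlier work}
The idempotents $e_m$ and their use as a test of dimension are due to J.~Smith, who introduced them in stable homotopy theory, see \cite[App.~C]{Rav92}. Torsion Chow motives were constructed by Gorchinskiy--Orlov \cite{GO13} and studied by Vishik \cite{Vis23}; the examples of \cite{GO13} are detected by torsion in singular cohomology. The unirationality of the Fermat surfaces that we use is due to Shioda and Shioda--Katsura \cite{Shi74}, \cite{SK79}, and Proposition \ref{vanish} is a standard argument with the diagonal of a surface, compare with \cite{Kah17}.

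That inseparable covers carry unexpected differential forms goes back to Mumford \cite{Mum61}. The construction of \S\ref{sec-forms} is the one exploited by Koll\'ar \cite{Kol95}, and the $p$-torsion of the surfaces $z^p=f(x,y)$ was studied by W.~Lang \cite{Lan84}. The substitution in \S\ref{model} is the analogue of one that is familiar for Fermat curves \cite{McC82}. For other pathologies of the integral Hodge filtration over ramified bases, see \cite{Li22}.

\subsection{What is not proved}
Our results are counterexamples. They do not supply a finitely generated $\Ainf$-cohomology for varieties of arbitrary reduction, and they say nothing against conservativity with $\Q$-coefficients. We do not know whether $M_{\overline\F_q}$ vanishes when $q$ has odd order modulo $p$, nor whether Theorem \ref{pairs} holds for $p=q$.

\subsection{The setup}\label{setup}
We fix a prime $p$. Varieties are smooth, projective, and geometrically connected. For a ring $\Lambda$, a summand of the Chow motive of a variety $W$ with $\Lambda$-coefficients is a pair $(W,e)$ in which $e\in \CH^{\dim W}(W\times W)\otimes\Lambda$ is idempotent. It is zero if and only if $e=0$.

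Let $\cO$ be a complete discrete valuation ring with a fraction field $K$ of characteristic $0$ and an algebraically closed residue field $k$. A \emph{smooth model} of a $K$-variety $X$ is a proper, smooth algebraic space $\cX$ over $\cO$ with generic fiber $X$ whose special fiber $Y$ is a projective scheme. A variety over a number field has \emph{potentially good reduction} at a place if it acquires a smooth model over some such $\cO$ that induces this place. We use the following facts.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item\label{sp} For a smooth model and every $n$, there is a specialization homomorphism $\CH^*(X^n)\to\CH^*(Y^n)$. It sends the generic fiber of an $\cO$-flat closed subspace of $\cX^n$ of pure relative dimension to its special fiber \cite[\S20.3]{Ful98}. The construction uses only the localization sequence and intersection with a principal divisor, which are available for algebraic spaces \cite[\emph{Chow Groups of Spaces}]{SP}.
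\item\label{artin} Let $\cZ$ be a flat, projective $\cO$-scheme whose generic fiber is a smooth surface and whose special fiber has only rational double points. After a finite extension of $K$, the surface $\cZ_K$ has a smooth model whose special fiber is the minimal resolution of $\cZ_k$ \cite{Art74}.
\item\label{CR} Chow correspondences between varieties over a perfect field act on their Hodge cohomology $\bigoplus_{i,j}H^j(-,\Omega^i)$, and the graph of an automorphism acts by transport of structure \cite[Thm.~3.1.8]{CR11}.
\end{enumerate}

\subsection{Conventions and additional notation}
We write $\chi(X)$ for the topological Euler characteristic, and we set
\[
h^{i,j}(Y):=\dim H^j(Y,\Omega^i_Y),\qquad h^{\ev}(Y):=\textstyle\sum_{i+j\text{ even}}h^{i,j}(Y).
\]
The Euler characteristics of the sheaves $\Omega^i$ are constant in a proper, smooth family. Thus, for a smooth model as above,
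\begin{equation}\label{euler}
\textstyle\sum_{i,j}(-1)^{i+j}h^{i,j}(Y)=\chi(X),\qquad\text{and hence}\qquad h^{\ev}(Y)\ge\chi(X)+h^{1,0}(Y).
\end{equation}

\section{The motives $S_m(X)$}\label{sec-smith}

In this section we define the motives $S_m(X)$. We then prove a criterion for their nonvanishing (Proposition \ref{nonvanish}) and a criterion for their vanishing (Proposition \ref{vanish}).

\subsection{The idempotent $e_m$}\label{idem}
For $m\ge1$, consider the partition
\[
\lambda:=\big((p-1)m,\ (p-1)(m-1),\ \dots,\ p-1\big)\qquad\text{of}\qquad n:=(p-1)\tbinom{m+1}2 .
\]
Fix a tableau of shape $\lambda$. In $\Z[\fS_n]$, let $R$ be the sum of the permutations that preserve its rows, and let $C$ be the signed sum of those that preserve its columns. Then $(RC)^2=H\cdot RC$, where $H$ is the product of the hook lengths of $\lambda$ \cite[4.12, 4.26]{FH91}.

The integer $H$ is prime to $p$. Indeed, the hook lengths in the first column form the set
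\[
B=\{p-1,\,2p-1,\,\dots,\,mp-1\}.
\]
The hook lengths in the row that starts with $\beta\in B$ are the $\beta-j$ with $0\le j<\beta$ and $j\notin B$. Every $j$ with $0\le j<\beta$ and $j\equiv\beta\bmod p$ lies in $B$, so none of them is divisible by $p$. We obtain the idempotent
\[
e_m:=H^{-1}RC\in\Z_{(p)}[\fS_n].
\]
The first column has $m$ boxes, so $e_m$ is a left multiple of the antisymmetrizer on $m$ of the $n$ letters.

\begin{lemma}\label{test}
Let $A$ be a nonzero commutative $\Z_{(p)}$-algebra, let $V=V_0\oplus V_1$ be a $\Z/2$-graded $A$-module with $V_0$ and $V_1$ finite free, and let $\fS_n$ act on $V^{\otimes n}$ with the Koszul signs.
\begin{enumerate}
\item If $V_1=0$ and $V_0$ has rank less than $m$, then $e_mV^{\otimes n}=0$.
\item If $V_0$ has rank at least $m$, then $e_mV^{\otimes n}\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), a tensor product of $m$ basis vectors has a repeated factor, so the antisymmetrizer on $m$ letters kills it. In (b), by passing to a direct summand, we may assume that $V=V_0=A^m$. Then $e_mV^{\otimes n}$ is the base change of the free $\Z_{(p)}$-module $e_m(\Z_{(p)}^m)^{\otimes n}$. The rank of the latter is the dimension of the Schur module of $\Q^m$ attached to $\lambda$. This dimension is positive because $\lambda$ has $m$ rows \cite[6.3]{FH91}.
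\end{proof}

\subsection{The motive $S_m(X)$}
For a variety $X$, the graphs $\Gamma_\sigma$ of the permutations of the factors of $X^n$ define a ring homomorphism from $\Z_{(p)}[\fS_n]$ to the ring of correspondences of $X^n$ with $\Z_{(p)}$-coefficients. We let $e_m(X)$ be the image of $e_m$ and set
\[
S_m(X):=(X^n,\,e_m(X)).
\]
If $X$ has a smooth model with special fiber $Y$, then the graphs extend to flat subspaces, so by \S\ref{setup}~\ref{sp},
\begin{equation}\label{sp-e}
e_m(X)\quad\text{specializes to}\quad e_m(Y).
\end{equation}

\begin{prop}\label{nonvanish}
Let $\cO$, $K$, $k$ be as in \S\ref{setup} with $k$ of characteristic $p$, and let $X$ be a variety over a subfield $F\subset K$. Suppose that $X_K$ has a smooth model whose special fiber $Y$ satisfies $h^{\ev}(Y)\ge m$. Then $S_m(X_L)$ is nonzero modulo $p$ for every field extension $L/F$.
\end{prop}

\begin{proof}
Suppose that $e_m(X_L)$ is divisible by $p$. We may enlarge $L$ so that it contains $\overline K$. Only finitely many cycles and rational equivalences witness the divisibility, so it holds over a finitely generated $\overline K$-subalgebra of $L$, which we may localize to be smooth. By pulling back to a $\overline K$-point, we see that it holds over $\overline K$, and hence over a finite extension of $K$.

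This extension does not change $Y$, so \eqref{sp-e} shows that $e_m(Y)$ is divisible by $p$. By \S\ref{setup}~\ref{CR}, the element $e_m$ then kills the Hodge cohomology of $Y^n$. By the K\"unneth formula, this cohomology is $V^{\otimes n}$, where $V=\bigoplus H^j(Y,\Omega^i_Y)$ is graded by the parity of $i+j$. This contradicts Lemma \ref{test}~(b).
\end{proof}

\begin{prop}\label{vanish}
Let $Y$ be a smooth, projective surface over an algebraically closed field of characteristic different from $p$. Suppose that $H^1_\et(Y,\Z/p)=0$ and that there is a dominant rational map $\PP^2\dashrightarrow Y$, possibly inseparable. Then $S_m(Y)=0$ for every $m>\chi(Y)$.
\end{prop}

\begin{proof}
By Poincar\'e duality, $H^*_\et(Y,\Z/p)$ is concentrated in even degrees. Thus $H^*_\et(Y,\Z_p)$ is free and concentrated in even degrees, and so is $H^*_\et(Y\times Y,\Z_p)$.

There is a generically finite morphism $Y'\to Y$ from an iterated blowup $Y'$ of $\PP^2$ at points. The group $H^2_\et(Y',\Q_p)$ is spanned by divisors, and the cycle class map is injective on $\CH^*(Y'\times Y')_\Q$. By the projection formula, both statements also hold for $Y$.

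By the Kummer sequence, the injection $\NS(Y)\otimes\Z_p\to H^2_\et(Y,\Z_p(1))$ has a torsion free cokernel, so it is an isomorphism. Hence $\NS(Y)\otimes\Z_{(p)}$ is free of rank $\chi(Y)-2$ and its intersection form is unimodular. Choose $D_i,D_i^*\in\Pic(Y)\otimes\Z_{(p)}$ that lift a pair of dual bases, choose a closed point $y\in Y$, and set
\[
t:=\Delta_Y-[y\times Y]-[Y\times y]-\textstyle\sum_iD_i\times D_i^*\ \in\ \CH^2(Y\times Y)\otimes\Z_{(p)}.
\]
The cohomology class of $t$ vanishes, so $t$ is torsion. By the theorem of Merkurjev--Suslin, the $p$-primary torsion of $\CH^2(Y\times Y)$ injects into $H^3_\et(Y\times Y,\Q_p/\Z_p(2))$ \cite[Cor.~4]{CSS83}. This group vanishes by the first paragraph, so $t=0$.

We have written $\Delta_Y=\sum_{i=1}^{\chi(Y)}a_i\times b_i$ with $a_i,b_i\in\CH^*(Y)\otimes\Z_{(p)}$. Consequently, on $Y^m\times Y^m$,
\[
\sum_{\sigma\in\fS_m}\sgn(\sigma)\,\Gamma_\sigma=\sum_{i_1,\dots,i_m}(a_{i_1}\times\dots\times a_{i_m})\times\sum_{\sigma\in\fS_m}\sgn(\sigma)\,b_{i_{\sigma(1)}}\times\dots\times b_{i_{\sigma(m)}} .
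\]
For $m>\chi(Y)$, two of the indices $i_1,\dots,i_m$ agree, so every inner sum vanishes. Since $e_m$ is a multiple of such an antisymmetrizer, $e_m(Y)=0$.
\end{proof}

\section{Differential forms on inseparable covers}\label{sec-forms}

By \eqref{euler}, a single nonzero $1$-form on the special fiber suffices for applying Proposition \ref{nonvanish} with $m=\chi(X)+1$. Lemma \ref{forms} is our source of such forms.

\subsection{The surface $Z$}\label{Z}
Let $k$ be an algebraically closed field of characteristic $p$ and let $r>1$ be a power of $p$. We consider an integral, projective surface $Z$ over $k$, a line bundle $N$ on $Z$, and a surjection $\theta\colon\Omega^1_Z\twoheadrightarrow N$, subject to the following condition:
\begin{equation}\label{local}
\begin{gathered}
\text{at each singular point, $Z$ is \'etale locally isomorphic to $uv=t^r$ at the origin,}\\
\text{in coordinates for which }\theta(du)=\theta(dv)=0 .
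\end{gathered}
\end{equation}
The singularities are rational double points of type $A_{r-1}$, so $Z$ is normal and its dualizing sheaf $\omega_Z$ is a line bundle. We let $Y\to Z$ be the minimal resolution. On the smooth locus, by taking determinants, we obtain an exact sequence
\begin{equation}\label{seq}
0\to(\omega_Z\otimes N^{-1})|_{Z^\sm}\to\Omega^1_{Z^\sm}\xrightarrow{\ \theta\ }N|_{Z^\sm}\to0 .
\end{equation}
Thus a section of $\omega_Z\otimes N^{-1}$ defines a rational $1$-form on $Y$.

\begin{eg}\label{morse}
Suppose that near a singular point $Z$ is given by $z^r=f$, where $f$ is a function on a smooth surface $B$, and that $\theta$ is the map to $\Omega^1_{Z/B}$. Suppose also that the corresponding critical point $b\in B$ of $f$ is \emph{nondegenerate}, that is, that the quadratic part of $f-f(b)$ is a product of two independent linear forms. Then the curve $f=f(b)$ has two smooth, transversal branches, so $f-f(b)=uv$ for \'etale local coordinates $u,v$ of $B$. Thus \eqref{local} holds with $t=z-f(b)^{1/r}$.
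\end{eg}

\begin{lemma}\label{forms}
A section of $\omega_Z\otimes N^{-1}$ defines a regular $1$-form on $Y$ if and only if it vanishes at every singular point of $Z$. In particular,
\[
h^{1,0}(Y)\ \ge\ \dim H^0(Z,\omega_Z\otimes N^{-1})-\#(Z\setminus Z^\sm).
\]
\end{lemma}

\begin{proof}
We work in the coordinates \eqref{local}. Since $d(uv)=0$, the form $du/u=-dv/v$ is regular and nowhere zero away from the origin, and $\theta$ kills it. By \eqref{seq} and normality, it corresponds to a local generator of $\omega_Z\otimes N^{-1}$. We therefore need to decide for which functions $h$ the form $h\,du/u$ is regular along the exceptional curves.

The orders of vanishing of $u$ along these curves are $1,2,\dots,r-1$. Thus $du/u$ has at most a simple pole along each of them, and it does have a pole along the first one. If $h$ vanishes at the origin, then it vanishes along every exceptional curve, so $h\,du/u$ is regular. Otherwise $h$ is a unit and the pole remains.
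\end{proof}

\section{The reduction of the Fermat surface of degree $p$ at $p$}\label{sec-fermat}

The goal of this section is to construct the smooth model that satisfies \eqref{ann}. Throughout, $p\ge7$, we let $X$ be the Fermat surface of Theorem \ref{main}, and $k:=\overline\F_p$. We set
\[
\chi:=\chi(X)=p^3-4p^2+6p\qquad\text{and}\qquad\delta:=\tbinom p3-(p^2-3p+3)=\tfrac{(p-1)(p-2)(p-6)}6-1>0 .
\]

\subsection{A model with rational double points}\label{model}
Let $\cO:=W(k)[\pi]$ with $\pi^p=p$. Set
\[
s:=x_0+x_1+x_2\qquad\text{and}\qquad G:=\tfrac1p\,(s^p-x_0^p-x_1^p-x_2^p)\in\Z[x_0,x_1,x_2].
\]
We substitute $x_3=\pi z-s$ into the Fermat equation and divide by $p$. The result is
\[
z^p-G+\textstyle\sum_{0<j<p}\tfrac1p\binom pj\,\pi^jz^j(-s)^{p-j}=0 .
\]
This equation defines a flat $\cO$-model of $X$ in $\PP^3_\cO$ with the special fiber
\[
Z\colon\quad z^p=G(x_0,x_1,x_2).
\]
The surface $Z$ lies in the total space of $\cO(1)$ over $\PP^2_k$, so $\Omega^1_{Z/\PP^2}\cong\cO_Z(-1)$. We let $\theta$ be the surjection from $\Omega^1_Z$ onto this line bundle.

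\begin{lemma}\label{sing}
The surface $Z$ has exactly $p^2-3p+3$ singular points. They lie over the points of
\[
\Sigma:=\{(x_0:x_1:x_2)\ \mid\ x_0,x_1,x_2\in\F_p^\times,\ \ x_0+x_1+x_2=1\},
\]
and they satisfy \eqref{local} with $r=p$.
\end{lemma}

\begin{proof}
The map $Z\to\PP^2_k$ is bijective. A point of $Z$ is singular if and only if all the partial derivatives $\partial G/\partial x_i=s^{p-1}-x_i^{p-1}$ vanish at it. These equations force $s\ne0$, and once we scale to $s=1$ they say that each $x_i$ lies in $\F_p^\times$. The number of pairs $(x_0,x_1)\in(\F_p^\times)^2$ with $x_0+x_1\ne1$ is $(p-1)^2-(p-2)=p^2-3p+3$.

On the chart $s=1$ we use the coordinates $x_0,x_1$, so that $x_2=1-x_0-x_1$, and we write $g$ for the restriction of $G$. Its partial derivatives are $g_i=x_2^{p-1}-x_i^{p-1}$. At a point of $\Sigma$ its Hessian is
\[
\det\begin{pmatrix}x_0^{-1}+x_2^{-1}&x_2^{-1}\\ x_2^{-1}&x_1^{-1}+x_2^{-1}\end{pmatrix}=\frac{x_0+x_1+x_2}{x_0x_1x_2}\ne0 .
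\]
Thus the critical points are nondegenerate and Example \ref{morse} applies.
\end{proof}

\subsection{The smooth model}\label{smooth}
By Lemma \ref{sing} and \S\ref{setup}~\ref{artin}, after replacing $\cO$ by a finite extension, we obtain a smooth model $\cX$ of $X$ whose special fiber is the minimal resolution $Y$ of $Z$. A thickening of a scheme is a scheme, so the $p$-adic completion $\fX$ of $\cX$ is a proper, smooth formal $\cO$-scheme.

\begin{thm}\label{fermat}
The special fiber $Y$ has the following properties.
\begin{enumerate}
\item We have $h^{1,0}(Y)\ge\delta$. In particular, $h^{\ev}(Y)>\chi$.
\item The de Rham cohomology $H^*_\dR(Y)$ is concentrated in even degrees and has dimension $\chi$.
\end{enumerate}
\end{thm}

\begin{proof}
By adjunction, $\omega_Z\otimes N^{-1}\cong\cO_Z(p-3)$. Its sections are the homogeneous polynomials of degree $p-3$ in $x_0,x_1,x_2,z$, which form a space of dimension $\binom p3$. Thus (a) follows from Lemmas \ref{forms} and \ref{sing} and from \eqref{euler}.

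For (b), by Poincar\'e duality and \eqref{euler}, it suffices to show that $H^1_\dR(Y)=0$. The singularities of $Z$ are rational, so $H^1(Y,\cO_Y)=H^1(Z,\cO_Z)=0$. Hence $H^1_\dR(Y)$ is the space of closed global $1$-forms. Let $\alpha$ be such a form.

Since $Z$ is normal, $\cO_Z(-1)$ has no nonzero sections over $Z^\sm$. By \eqref{seq} and Lemma \ref{forms}, the form $\alpha$ therefore comes from a homogeneous polynomial $h$ of degree $p-3$ that vanishes at the singular points of $Z$. On the chart $s=1$, the sheaf $\omega_Z$ is generated by the residue $dz\wedge dx_0/g_1$ and $N$ is generated by $dz$. Thus, up to a nonzero constant,
\[
\alpha=h(x_0,x_1,z)\,\frac{dx_0}{g_1}.
\]
Where $g_1\ne0$, the functions $x_0,z$ are \'etale coordinates on $Z$. The corresponding derivation $\partial/\partial z$ kills $x_1$, because $g_0\,dx_0+g_1\,dx_1=0$ on $Z$. Consequently,
\[
0=d\alpha=\frac{\partial h}{\partial z}\cdot\frac{dz\wedge dx_0}{g_1}.
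\]
The polynomial $\partial h/\partial z$ vanishes on $Z$ and has degree less than $p$, so it is zero. Since $h$ also has degree less than $p$, it does not involve $z$.

Thus $h$ is a polynomial in $x_0,x_1$ of degree at most $p-3$ that vanishes on $\Sigma$. For each $a\in\F_p^\times$, the line $x_0=a$ contains at least $p-2$ points of $\Sigma$, so $h$ vanishes on this line. There are $p-1$ such lines, so $h=0$.
\end{proof}

\begin{rem}
By Theorem \ref{fermat}~(b), every $H^i_\dR(\fX/\cO)$ is free. In contrast, $H^0(\fX,\Omega^1)=0$, so the submodule of $H^1(\fX,\Omega^1)$ killed by a uniformizer is isomorphic to $H^0(Y,\Omega^1_Y)$. Thus the torsion of $H^1(\fX,\Omega^1)$ has at least $\delta\sim p^3/6$ cyclic summands.
\end{rem}

\section{The motive $M$ and its realizations}\label{sec-main}

We now prove Theorem \ref{main}. We keep the notation of \S\ref{sec-fermat} and set
\[
m:=\chi+1\qquad\text{and}\qquad n:=(p-1)\tbinom{m+1}2 .
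\]
The first step is to pass from $\Z_{(p)}$-coefficients to $\Z$-coefficients.

\begin{lemma}\label{torsion}
There is a unique $p$-primary torsion class $\varepsilon\in\CH^{2n}(X^n\times X^n)$ that maps to $e_m(X)$. It is idempotent.
\end{lemma}

\begin{proof}
The cohomology $H^*(X(\C),\Z)$ is free of rank $\chi$ and concentrated in even degrees. By Lemma \ref{test}~(a),
\begin{equation}\label{betti}
e_m\,H^*(X^n(\C),\Z_{(p)})=0 .
\end{equation}
The product of the curves $x_0^p+x_1^p=1$ and $x_2^p+x_3^p=-1$ dominates $X$. Thus the rational motive of $X_{\overline\Q}$ is a summand of that of a product of two projective curves blown up at finitely many points. It is therefore finite dimensional in the sense of Kimura, and so is every summand of its tensor powers. A finite dimensional motive with no cohomology is zero \cite[Cor.~7.3]{Kim05}, so \eqref{betti} implies that $e_m(X_{\overline\Q})$ is torsion. By a transfer argument, so is $e_m(X)$.

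For any abelian group $A$, the $p$-primary torsion of $A$ maps isomorphically onto the torsion of $A\otimes\Z_{(p)}$. This gives $\varepsilon$. The class $\varepsilon^2-\varepsilon$ is $p$-primary torsion and maps to zero, so it vanishes.
\end{proof}

\subsection{The realizations of $M$}\label{realizations}
We set $M:=(X^n,\varepsilon)$. Since a power of $p$ kills $\varepsilon$, every additive functor to a $\Z[\frac1p]$-linear category kills $M$. This covers all the $\ell$-adic theories for $\ell\neq p$, in particular the \'etale, de Rham, crystalline, and $\Ainf$-cohomologies at $\ell$.

At the prime $p$, the theories are $\Z_p$-linear, so $\varepsilon$ is the combination $e_m$ of permutations of the factors. These permutations act on the smooth model $\fX^n$. Let $\C_p$ be the completed algebraic closure of $\cO[\frac1p]$, with ring of integers $\cO_{\C_p}$. The cohomologies of $M$ at $p$ are the direct summands cut out by $e_m$ in
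\begin{equation}\label{four}
R\Gamma_{\Ainf}(\fX^n_{\cO_{\C_p}}),\qquad R\Gamma_\dR(\fX^n/\cO),\qquad R\Gamma_\cris(Y^n/W(k)),\qquad R\Gamma_\et(X^n_{\C_p},\Z_p).
\end{equation}
Since $M$ is defined over $\Q$, all the places of $\overline\Q$ above $p$ play the same role.

\begin{prop}\label{invisible}
The idempotent $e_m$ cuts out the zero summand in each of the complexes \eqref{four}.
\end{prop}

\begin{proof}
For the \'etale cohomology, this follows from \eqref{betti}. The other three are perfect complexes over the local rings $\Ainf$, $\cO$, and $W(k)$. The derived base change of each to the residue field $k$ is $R\Gamma_\dR(Y^n/k)$, functorially in automorphisms (see \cite[Thms.~1.8 and 14.3]{BMS18} or \cite[\S7.2]{CK19}). By the K\"unneth formula, Theorem \ref{fermat}~(b), and Lemma \ref{test}~(a), we have $e_mH^*_\dR(Y^n)=0$. A perfect complex over a local ring vanishes if its derived base change to the residue field does.
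\end{proof}

\begin{lemma}[\cite{Shi74}, \cite{SK79}]\label{unirational}
If a prime $q\ne p$ has even order in $\F_p^\times$, then $X_{\overline\F_q}$ is unirational.
\end{lemma}

\begin{proof}
We recall the argument. There is a power $Q$ of $q$ with $p\mid Q+1$. By raising the coordinates to the power $(Q+1)/p$, we see that the Fermat surface of degree $Q+1$ covers $X_{\overline\F_q}$. All nondegenerate Hermitian forms of rank $4$ over $\F_{Q^2}$ are isomorphic, so that surface has the affine equation
\[
y_1+y_1^Q+y_2^Qy_3+y_2y_3^Q=0 .
\]
Adjoin to its function field an element $a$ with $a^Q=y_2$, and set $c:=y_1+ay_3$. The equation becomes $y_1+a^{Q^2}y_3=-c^Q$. These two linear equations show that $y_1,y_3\in\overline\F_q(a,c)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{fermat}~(a), we have $h^{\ev}(Y)\ge m$, so (a) follows from Proposition \ref{nonvanish}.

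For (b), the Fermat equation defines a smooth, projective $\Z[\frac1p]$-scheme. Its fiber $X_{\overline\F_q}$ is a smooth surface in $\PP^3$, so $H^1_\et(X_{\overline\F_q},\Z/p)=0$. By Lemma \ref{unirational} and Proposition \ref{vanish}, we have $e_m(X_{\overline\F_q})=0$. By \eqref{sp-e}, the specialization of $\varepsilon$ is thus a $p$-primary torsion class that vanishes after tensoring with $\Z_{(p)}$. Hence it is zero.

For (c), the group $H^*(X^n(\C),\Z)$ is torsion free, so the torsion correspondence $\varepsilon$ kills it. The remaining assertions are \S\ref{realizations} and Proposition \ref{invisible}. \qed

\begin{eg}
For the Fermat septic, $Z$ has $31$ singular points of type $A_6$, and $\chi=189$ and $\delta=4$. The motive $S_{190}(X)$ is nonzero over $\C$, and it vanishes over $\overline\F_q$ for every prime $q\equiv3,5,6\bmod 7$.
\end{eg}

\section{Specialization for an arbitrary pair of primes}\label{sec-pairs}

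Our final goal is Theorem \ref{pairs}. We use hypersurfaces in $(\PP^1)^3$ that become purely inseparable over one pair of factors in characteristic $p$, and over another pair in characteristic $q$.

\begin{lemma}\label{tridegree}
Let $k$ be an algebraically closed field of positive characteristic, let $r\ge8$ be a power of this characteristic, and let $a,b\ge8$. There is a hypersurface $Z\subset(\PP^1_k)^3$ of tridegree $(r,a,b)$ with only rational double points whose minimal resolution $Y$ is unirational and has $h^{1,0}(Y)>0$.
\end{lemma}

\begin{proof}
Set $B:=\PP^1\times\PP^1$ and $L:=\cO(a,b)$. The sections of $L$ generate the $2$-jets at every point. Having a degenerate singularity at a given point is therefore a condition of codimension $4$, and the curves with some degenerate singular point have codimension at least $2$ in $|L|$. Thus a general pencil $\langle A_0,A_1\rangle\subset|L|$ has a smooth general member, has only nondegenerate singular points on its members, and, by the Bertini theorem, has transversal base points. We let
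\[
Z\subset\PP^1\times B\qquad\text{be given by}\qquad z_0^rA_0+z_1^rA_1=0 ,
\]
and we let $\theta$ be the surjection from $\Omega^1_Z$ onto $N:=\Omega^1_{Z/B}\cong\cO_Z(-2,0,0)$.

The singular points of $Z$ correspond bijectively to the singular points of the members of the pencil. These are not base points, so Example \ref{morse} applies with $f=-A_0/A_1$ or its inverse, and \eqref{local} holds. They are the finitely many points at which the $1$-jets of $A_0$ and $A_1$ are linearly dependent. Their number is thus at most the second Chern number of the bundle of $1$-jets of $L$, which is
\[
3L^2+2K_B\cdot L+c_2(B)=6ab-4a-4b+4<6ab .
\]
On the other hand, $\omega_Z\otimes N^{-1}\cong\cO_Z(r,a-2,b-2)$. The sections of $\cO(r,a-2,b-2)$ restrict injectively to $Z$, and they form a space of dimension
\[
(r+1)(a-1)(b-1)\ \ge\ 9\cdot(\tfrac78)^2\,ab\ >\ 6ab .
\]
Lemma \ref{forms} then gives $h^{1,0}(Y)>0$. Finally, $k(Z)$ is contained in the rational function field $k(B)^{1/r}$, so $Y$ is unirational.
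\end{proof}

\subsection{Proof of Theorem \ref{pairs}}
Choose a power $r\ge8$ of $p$ and a power $r'\ge8$ of $q$. Lemma \ref{tridegree}, applied with the first and then with the second factor in the distinguished role, gives hypersurfaces
\[
Z\subset(\PP^1_{\overline\F_p})^3\qquad\text{and}\qquad Z'\subset(\PP^1_{\overline\F_q})^3\qquad\text{of the same tridegree }(r,r',8).
\]
Let $Y$ and $Y'$ be their minimal resolutions. Choose a number field $F$ and primes $\mathfrak p\mid p$ and $\mathfrak q\mid q$ of $F$ whose residue fields contain the coefficients of equations for $Z$ and $Z'$, respectively. By the Chinese remainder theorem, the forms over $\cO_F$ that reduce to both equations are Zariski dense in the space of all forms of this tridegree. Hence one of them defines a smooth surface $X$ over $F$. By \S\ref{setup}~\ref{artin}, this $X$ has potentially good reduction at $\mathfrak p$ and at $\mathfrak q$, with the special fibers $Y$ and $Y'$. We set
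\[
m:=\chi(X)+1\qquad\text{and}\qquad M:=S_m(X).
\]

Since $h^{1,0}(Y)>0$, the inequality \eqref{euler} and Proposition \ref{nonvanish} show that $M$ is nonzero modulo $p$ over every extension of $F$.

By the Lefschetz hyperplane theorem, $X(\C)$ is simply connected. By smooth and proper base change, $H^1_\et(Y',\Z/p)=0$ and $\chi(Y')=\chi(X)$. Since $Y'$ is unirational, Proposition \ref{vanish} gives $S_m(Y')=0$. By \eqref{sp-e}, this is the geometric special fiber of $M$ at $\mathfrak q$. \qed

\end{document}
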